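\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem*{thmA}{Theorem 4.2}
\newtheorem*{thmB}{Theorem 5.2}
\newtheorem*{thmC}{Theorem 6.2}

\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\newcommand{\ed}{\operatorname{e-dim}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title[Stable cohomotopy dimension and selections]
{Stable cohomotopy dimension and selections of multivalued mappings
of infinite-dimensional spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Extension dimension; stable cohomotopy; continuous selection;
$C$-space; cell-like mapping}
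\subjclass{Primary: 55M10, 54C65; Secondary: 54F45, 55P47}

\begin{abstract}
We construct an infinite-dimensional compactum of stable cohomotopy
dimension two. This answers Dranishnikov's stable version of
Alexandroff's problem. We also prove that Michael's $G_\delta$-selection
property characterizes $C$-spaces, and that the finite-dimensional
selection theorem fails over every infinite-dimensional compactum.
Applications to cell-like mappings and approximations are given.
\end{abstract}

\maketitle

\section{Introduction and Preliminary Definitions}\label{S:intro}

The convex-valued selection theorem of E.~Michael holds over any
paracompact space. When convexity is replaced by a homotopy
condition~\cite{Mi56}, or when the values are no longer closed, the
dimension of the domain begins to matter. Extension dimension provides a
language for such restrictions. For a CW-complex $L$ one writes
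$\ed X\le[L]$ if mappings from closed subsets of $X$ to $L$ always extend
over $X$. Brodsky, Chigogidze and Karasev~\cite{BCK} proved approximation
and selection theorems for such spaces under the standing assumption
$[L]\le[S^n]$, which makes $X$ finite-dimensional. In this paper we solve
three problems about what lies beyond that assumption.

The first problem is whether finite-dimensionality can be recognized by
cohomology. Alexandroff showed that $\dim X=\dim_\Z X$ for
finite-dimensional compacta and asked if this is always so.
Dranishnikov~\cite{Dr88} found an infinite-dimensional compactum with
$\dim_\Z X=3$, and Dydak and Walsh~\cite{DW} found one with
$\dim_\Z X=2$. The infinite dimension of Dranishnikov's example is
detected by $K$-theory, so it remained possible that generalized
cohomology always detects dimension. The universal theory for this
purpose is stable cohomotopy $\pi^*$.

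\begin{defin}
A compactum $X$ has {\it stable cohomotopy dimension} $\le n$ (notation:
$\dim_\pi X\le n$) if $\pi^k(X,A)=0$ for all $k>n$ and all closed
$A\subset X$.
\end{defin}

We have $\dim_\Z X\le\dim_\pi X\le\dim X$, and a bound on $\dim_\pi X$
gives a bound for every connective cohomology theory
(Lemma~\ref{lemspectra}). Dranishnikov asked whether $\dim_\pi X=\dim X$
for all compacta; see~\cite{Dr90},~\cite{Dr92}. Our main theorem says
that this is false.

\begin{thmA}
There exists a compactum $X$ such that
\begin{itemize}
\item[(1)] $\dim X=\infty$;
\item[(2)] $\dim_\pi X=\dim_\Z X=2$, and $\ed X\le[L]$ for every simply
connected infinite loop space $L$;
\item[(3)] all finite powers of $X$ are weakly infinite-dimensional, and
$X$ is not a $C$-space.
\end{itemize}
\end{thmA}

The number $2$ is the least possible, since $\dim_\Z X\le1$ implies
$\dim X\le1$. Part~(3) shows that Alexandroff's problem, which has a
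positive answer for $C$-spaces (Ancel~\cite{An}), has a negative answer
for weakly infinite-dimensional compacta. A weakly infinite-dimensional
compactum without property $C$ was announced by Borst~\cite{Bo}; we do
not use it. As an application we obtain a cell-like mapping of $S^5$ which
raises dimension and yet induces isomorphisms in every generalized
cohomology theory over every closed set (Theorem~\ref{thmcelllike}).

The ingredients of Theorem~\ref{thmmain} come from two different
subjects. One is the construction of compacta from the Sullivan
conjecture, due to Dydak and Walsh~\cite{DW}, in the form given to it by
Levin~\cite{Le}. The other is McGibbon's theorem~\cite{McG} that finite
complexes do not see simply connected infinite loop spaces after
$p$-completion. That these two together settle the problem seems not to
have been noticed. We prove the cases of both that we need. Part~(3) also
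uses an observation of Dranishnikov~\cite{Dr92} (Lemma~\ref{lemwid}).

The second problem is Michael's $G_\delta$-problem
\cite[Problem~396]{Mi90}: does the convex-valued theorem survive if the
values are only closed in a convex $G_\delta$-subset of a Banach space?
Gutev and Valov~\cite{GV} proved that it does over paracompact
$C$-spaces, and Filippov~\cite{Fi} gave a counterexample in general. It
was asked whether this selection property characterizes $C$-spaces;
see~\cite[Section~2]{RS}. The closest result is that of
Karasev~\cite{Ka}: a compactum with this property is weakly
infinite-dimensional. We give the full answer.

\begin{thmB}
For a paracompact space $X$ the following are equivalent:
\begin{itemize}
\item[(1)] $X$ is a $C$-space;
\item[(2)] if $Y$ is a $G_\delta$-subset of a Banach space, then every
lower semicontinuous mapping $F\colon X\to Y$ whose values are convex and
closed in $Y$ has a continuous selection;
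\item[(3)] the same holds for convex $G_\delta$-subsets $Y$.
\end{itemize}
\end{thmB}

Like Filippov, we work in a space of probability measures. The new idea
is to take for $Y$ the measures on a tree of coverings which are carried
by sets of zero length. A selection then has to concentrate its mass, and
this bounds the order of a refinement by a number fixed in advance.

The third problem is whether the finite-dimensional selection theorem
extends to a wider class of domains when the values are absolute retracts
in a uniform way. Pixley~\cite{Pi} showed that it does not extend to the
Hilbert cube. This left $C$-spaces as the natural candidate; see the
discussion in~\cite{Gu}. We use a very strong form of uniformity.

\begin{defin}
A family $\mathcal S$ of compact subsets of $l_2$ is a {\it uniform family
of retracts} if there are retractions $r_S\colon l_2\to S$,
$S\in\mathcal S$, with the following property: for every $\ep>0$ there is
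$\delta>0$ such that $\|r_S(y)-y\|<\ep$ whenever $S\in\mathcal S$ and
$\dist(y,S)<\delta$.
\end{defin}

\begin{thmC}
For a metrizable space $X$ the following are equivalent:
\begin{itemize}
\item[(1)] $X$ is locally finite-dimensional;
\item[(2)] every lower semicontinuous mapping $F\colon X\to l_2$ whose
values form a uniform family of retracts has a continuous selection.
\end{itemize}
\end{thmC}

Thus the theorem already fails over countable-dimensional compacta.

Sections~\ref{S:stable}--\ref{S:example} contain the proof of the main
theorem. Sections~\ref{S:convex} and~\ref{S:retracts} deal with
selections and can be read independently. Applications are collected in
Section~\ref{S:appl}.

We now fix the terminology. Compacta are metrizable, singlevalued
mappings are continuous, and multivalued mappings have non-empty values.
A multivalued mapping {\it admits approximations} if each neighbourhood
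of its graph contains the graph of a singlevalued mapping. A space is a
{\it $C$-space} if for every sequence $\{\mathcal U_j\}$ of its open
coverings there are disjoint families $\mathcal V_j$ of open sets such
that $\mathcal V_j$ refines $\mathcal U_j$ and $\bigcup_j\mathcal V_j$ is
a covering. A mapping $g$ of $X$ to a cell $D$ is {\it inessential} if its
restriction $g^{-1}(\partial D)\to\partial D$ extends to a mapping
$X\to\partial D$. A compactum $X$ is {\it weakly infinite-dimensional} if
for any mappings $f_1,f_2,\dots$ of $X$ to $I=[-1,1]$ the mapping
$(f_1,\dots,f_N)\colon X\to I^N$ is inessential for some $N$. For
classical dimension theory we refer to~\cite{En}.

For a spectrum $E$ and a compact pair $(X,A)$, the group $E^k(X,A)$
consists of pointed homotopy classes of mappings from $X/A$ to the $k$-th
space of an $\Omega$-spectrum of CW-complexes representing $E$. Here
$X/\varnothing$ is $X$ with an added base point. These groups have the
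usual exact sequences and are continuous with respect to inverse limits of
compact pairs. They are exact in $E$ and commute with directed homotopy
colimits of spectra. The sphere spectrum gives $\pi^k(X,A)$. Its $k$-th
space is $QS^k=\varinjlim\Omega^mS^{k+m}$, which we replace by a homotopy
equivalent countable simplicial complex.

For a locally closed subset $S$ of a compactum put
$\pi_c^k(S)=\pi^k(\overline S,\overline S\setminus S)$. This group depends
only on the space $S$. If $U$ is open in $S$, the sequence
$$\pi_c^k(U)\to\pi_c^k(S)\to\pi_c^k(S\setminus U)\eqno{(\dag)}$$
is exact. Also, $\pi_c^k$ takes increasing unions of open sets to direct
limits.

\section{Stable cohomotopy dimension}\label{S:stable}

Let $\dim_\pi X\le n$ and let $A\subset B$ be closed in $X$. The exact
sequence $\pi^k(X,A)\to\pi^k(B,A)\to\pi^{k+1}(X,B)$ shows that
$\pi^k(B,A)=0$ for $k>n$. Hence $\dim_\pi B\le n$, and $\pi^k_c(S)=0$ for
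all $k>n$ and all locally closed $S\subset X$.

\begin{lem}\label{lemspectra}
Let $\dim_\pi X\le n$ and let $E$ be a spectrum with $\pi_iE=0$ for
$i<c$. Then $E^k(X,A)=0$ for all $k>n-c$ and all closed $A\subset X$. In
particular, $\dim_\Z X\le n$, and $\ed X\le[\Omega^\infty E]$ if
$c\ge n$.
\end{lem}

\begin{proof}
If $E$ is a sphere of dimension $j\ge c$, then
$E^k(X,A)=\pi^{k+j}(X,A)=0$. By exactness the claim follows for finite
spectra with cells of dimension $\ge c$, and $E$ is a directed colimit of
such spectra. The Eilenberg--MacLane spectrum gives $\dim_\Z X\le n$.

If $c\ge n$, then $E^1(X,A)=0$, so $E^0(X)\to E^0(A)$ is onto. Thus every
mapping $A\to\Omega^\infty E$ extends over $X$ up to homotopy, and
therefore it extends.
\end{proof}

\begin{lem}\label{lemextension}
If $X$ is a compactum and $\ed X\le[QS^k]$ for all $k\ge2$, then
$\dim_\pi X\le2$.
\end{lem}

\begin{proof}
Fix $k\ge2$. By assumption $\pi^k(B)\to\pi^k(A)$ is onto for all closed
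$A\subset B\subset X$. The exact sequence of a pair and the
Mayer--Vietoris sequence show that the homomorphisms
$$\pi^{k+1}(X,A)\to\pi^{k+1}(X),\qquad
\pi^{k+1}(B_1\cup B_2)\to\pi^{k+1}(B_1)\oplus\pi^{k+1}(B_2)$$
are injective for all closed $A,B_1,B_2$. Since $QS^{k+1}$ is connected
and locally contractible, any element of $\pi^{k+1}(X)$ vanishes on the
members of some finite closed covering of $X$. By the second injection it
is zero. By the first one, $\pi^{k+1}(X,A)=0$.
\end{proof}

\begin{lem}\label{lemproduct}
$\dim_\pi(X\times Y)\le\dim_\pi X+\dim_\pi Y$ for any compacta $X$ and
$Y$.
\end{lem}

\begin{proof}
Let $\dim_\pi X\le n$, $\dim_\pi Y\le m$ and $k>n+m$. We first show that
$\pi_c^k(S\times T)=0$ for locally closed $S\subset X$ and $T\subset Y$.
Write $\overline T/(\overline T\setminus T)$ as the limit of an inverse
sequence of pointed compact polyhedra $R_j$. Let $E$ be the homotopy
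colimit of their Spanier--Whitehead duals. By duality and continuity,
$$\pi_iE=\pi_c^{-i}(T),\qquad
E^k(\overline S,\overline S\setminus S)=\pi_c^k(S\times T).$$
The first group vanishes for $i<-m$, so the second vanishes by
Lemma~\ref{lemspectra}.

Now let $U$ be a union of open rectangles $V_i\times W_i$,
$1\le i\le r$. We show by induction on $r$ that
$\pi_c^k(U\cap(S\times T))=0$ for all $S$ and $T$ as above. Split $S$ into
$S\cap V_r$ and $S\setminus V_r$, and split $T$ into $T\cap W_r$ and
$T\setminus W_r$. By $(\dag)$ it is enough to consider the four resulting
rectangles. One of them lies in $U$, and the first paragraph applies to
it. The other three miss $V_r\times W_r$, and the inductive hypothesis
applies to them.

Every open subset of $X\times Y$ is an increasing union of such sets $U$,
and the lemma follows.
\end{proof}

The next lemma is due to Dranishnikov~\cite{Dr92}. We include its short
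proof.

\begin{lem}\label{lemwid}
A compactum $X$ with $\dim_\pi X<\infty$ is weakly infinite-dimensional.
\end{lem}

\begin{proof}
Given mappings $f_i\colon X\to I$, put $F_N=(f_1,\dots,f_N)$ and
$A_N=F_N^{-1}(\partial I^N)$. Let
$u_N\colon X/A_N\to I^N/\partial I^N=S^N$ be the induced mapping. Take
$k>\dim_\pi X$. Then $u_k$ is zero in $\pi^k(X,A_k)$, so by compactness
some suspension $\Sigma^mu_k$ is null-homotopic. For $N=k+m$ the mapping
$u_N$ is the composition
$$X/A_N\longrightarrow(X/A_k)\wedge(I^m/\partial I^m)
\xrightarrow{\ \Sigma^mu_k\ }S^N,$$
where the first arrow is $x\mapsto x\wedge(f_{k+1}(x),\dots,f_N(x))$.
Hence $u_N$ is null-homotopic as a pointed mapping.

Let $c\colon\partial I^{N+1}\to S^N$ collapse the complement of the open
top face. It is a homotopy equivalence. The mapping
$c\circ F_{N+1}|_{A_{N+1}}$ agrees with $u_N$ on $f_{N+1}^{-1}(1)$ and is
constant on $A_N\cup f_{N+1}^{-1}(-1)$. The null-homotopy of $u_N$ is
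stationary on $A_N$, so this mapping is null-homotopic. Therefore
$F_{N+1}|_{A_{N+1}}$ is null-homotopic in $\partial I^{N+1}$ and extends
over $X$.
\end{proof}

\section{Mappings of infinite loop spaces to a Moore space}\label{S:loop}

Fix a prime $p$ and let $M=S^3\cup_pe^4$ be the Moore space. It is a
$2$-connected, non-contractible finite complex. By Serre's theorem all its
homotopy groups are finite $p$-groups.

\begin{defin}
A connected complex $K$ is {\it $M$-trivial} if the inclusion of constant
mappings $M\to\Map(K,M)$ is a weak homotopy equivalence.
\end{defin}

Equivalently, the space of pointed mappings $K\to M$ is weakly
contractible. The following facts are known.

\begin{lem}\label{lemfacts}
\begin{itemize}
\item[(a)] If $G$ is a locally finite group, then $BG$ is $M$-trivial.
\item[(b)] Let $F\to E\to B$ be a fibration sequence of connected
complexes with $M$-trivial $F$. Then $E$ is $M$-trivial if and only if
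$B$ is.
\item[(c)] Let $K\to K'$ be a mapping of connected complexes which is an
isomorphism on homology mod $p$. Then $K$ is $M$-trivial if and only if
$K'$ is.
\end{itemize}
\end{lem}

\begin{proof}
Part (a) is Miller's theorem \cite[Theorem~A]{Mil}, which holds for every
connected finite-dimensional target. In (b) the mapping
$\Map(B,M)\to\Map(E,M)$ is a weak equivalence by the Zabrodsky lemma
\cite[Proposition~3.4]{Dw}. In (c) we may assume that $K\subset K'$. All
groups $H^*(K',K;\pi_iM)$ vanish, so $\Map(K',M)\to\Map(K,M)$ is a weak
equivalence by obstruction theory.
\end{proof}

We need the following case of McGibbon's theorem~\cite{McG}.

\begin{pro}\label{proQS}
The space $QS^k$ is $M$-trivial for every $k\ge2$.
\end{pro}

\begin{proof}
Let $Q_0$ be the base point component of $QS^0$, and let $\Sigma_\infty$
be the union of the finite symmetric groups. By the
Barratt--Priddy--Quillen theorem~\cite{BP} there is a homology equivalence
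$B\Sigma_\infty\to Q_0$. Thus $Q_0$ is $M$-trivial by (a) and (c). So is
$K(\Z,2)$, because $B(\Z/p^\infty)\to K(\Z,2)$ is an isomorphism on
homology mod $p$.

Let $Q_1$ be the universal cover of $QS^1$ and $Q_2$ the $2$-connected
cover of $QS^2$. Then $\Omega Q_1\simeq Q_0$ and $\Omega Q_2\simeq Q_1$.
Applying (b) to the path fibrations, we see that $Q_1$ and $Q_2$ are
$M$-trivial. Applying it to $Q_2\to QS^2\to K(\Z,2)$, we see that $QS^2$
is $M$-trivial. Since $\Omega QS^{k+1}\simeq QS^k$, the path fibrations
complete the proof by induction.
\end{proof}

\section{The stable Alexandroff problem}\label{S:example}

The following lemma solves one extension problem without destroying a
given essential mapping to $M$. Its idea comes from~\cite{DW}
and~\cite{Le}.

\begin{lem}\label{lemstep}
Let $K$ be a countable $M$-trivial simplicial complex. Let $P$ be a
compact polyhedron, $A\subset P$ a closed set, $g\colon A\to K$ a mapping,
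and $f\colon P\to M$ a mapping which is not null-homotopic. Then there are
a compact polyhedron $P'$ and a mapping $q\colon P'\to P$ such that
$f\circ q$ is not null-homotopic and $g\circ q|_{q^{-1}(A)}$ extends over
$P'$.
\end{lem}

\begin{proof}
Write $K$ as the union of finite subcomplexes
$K_1\subset K_2\subset\dots$ with $g(A)\subset K_1$. Extend $g$ over a
neighbourhood of $A$ as a mapping to $K_1$. Choose subpolyhedra $N$ and
$C$ of $P$ such that $P=N\cup C$, $A\cap C=\varnothing$, and $g$ is
defined on $N$. By the homotopy extension theorem we may replace $g$ by a
homotopic mapping, so we assume that $g\colon N\to K_1$ is piecewise
linear. Let $\Gamma\subset P\times K$ be its graph, and put
$$\widetilde P=\Gamma\cup(C\times K),\qquad P_m=\Gamma\cup(C\times K_m).$$
Let $q\colon\widetilde P\to P$ be the projection. The set $q^{-1}(A)$ lies
in $\Gamma$, so the projection $\widetilde P\to K$ extends
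$g\circ q|_{q^{-1}(A)}$. It remains to find $m$ such that
$f\circ q|_{P_m}$ is not null-homotopic.

The space $\Map(\widetilde P,M)$ is the fibered product of
$$\Map(N,M)\longrightarrow\Map(N\cap C,M)\longleftarrow
\Map(C\times K,M),$$
and the left arrow is a fibration. The space $\Map(P,M)$ is the same
fibered product with $C$ in place of $C\times K$. Since $K$ is
$M$-trivial, $\Map(C,M)\to\Map(C\times K,M)$ is a weak equivalence. Hence
so is $q^*\colon\Map(P,M)\to\Map(\widetilde P,M)$, and $f\circ q$ is not
null-homotopic on $\widetilde P$.

Suppose that $f\circ q$ is null-homotopic on every $P_m$. Let $H_m$ be the
set of homotopies from $f\circ q|_{P_m}$ to a fixed constant mapping,
taken up to homotopy relative to the ends. It is in bijection with the
fundamental group of $\Map(P_m,M)$ at the constant mapping. This group is
finite, since $P_m$ is a compact polyhedron and all homotopy groups of $M$
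are finite. An inverse sequence of non-empty finite sets has a non-empty
limit, so we can choose compatible elements of the sets $H_m$. By the
homotopy extension theorem they have representatives which extend one
another. Together these give a null-homotopy of $f\circ q$ on
$\widetilde P$, a contradiction.
\end{proof}

\begin{thm}\label{thmmain}
There exists a compactum $X$ such that
\begin{itemize}
\item[(1)] $\dim X=\infty$;
\item[(2)] $\dim_\pi X=\dim_\Z X=2$, and $\ed X\le[L]$ for every simply
connected infinite loop space $L$;
\item[(3)] all finite powers of $X$ are weakly infinite-dimensional, and
$X$ is not a $C$-space.
\end{itemize}
\end{thm}

\begin{proof}
By a {\it problem} on a triangulated compact polyhedron we mean a
subcomplex $A$ of one of its iterated barycentric subdivisions, together
with an integer $k\ge2$ and a homotopy class of mappings $A\to QS^k$. Each
polyhedron carries countably many problems.

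We construct an inverse sequence
$M=P_0\leftarrow P_1\leftarrow\cdots$ of compact polyhedra, with bonding
mappings $q^j_i\colon P_j\to P_i$, such that no $q^j_0$ is null-homotopic.
Choose in advance disjoint infinite sets $J_i\subset\{i,i+1,\dots\}$ whose
union is the set of all non-negative integers. As soon as $P_i$ is
constructed and triangulated, list its problems by the elements of $J_i$.

Suppose that $P_j$ is constructed. The index $j$ belongs to some $J_i$
with $i\le j$ and names a problem $g\colon A\to QS^k$ on $P_i$. By
Proposition~\ref{proQS} we can apply Lemma~\ref{lemstep} to the mappings
$$g\circ q^j_i\colon(q^j_i)^{-1}(A)\to QS^k,\qquad q^j_0\colon P_j\to M.$$
This gives $P_{j+1}$ and $q^{j+1}_j$. Let $X$ be the limit of the
sequence, with projections $q_i\colon X\to P_i$. By continuity of homotopy
classes, $q_0\colon X\to M$ is not null-homotopic.

Let $B\subset X$ be closed and let $h\colon B\to QS^k$, $k\ge2$. Since $B$
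is the limit of the sets $q_i(B)$, the mapping $h$ is homotopic to
$g\circ q_i|_B$ for some $i$ and some $g\colon q_i(B)\to QS^k$. Extend $g$
over a subcomplex $A\supset q_i(B)$ of an iterated subdivision of $P_i$.
The resulting problem was solved at some step, so $g\circ q_i|_B$ extends
over $X$. Then $h$ extends as well. Thus $\ed X\le[QS^k]$ for all $k\ge2$,
and $\dim_\pi X\le2$ by Lemma~\ref{lemextension}. By
Lemma~\ref{lemspectra}, $\dim_\Z X\le2$ and $\ed X\le[L]$ for every simply
connected infinite loop space $L$.

If $X$ were finite-dimensional, Alexandroff's theorem would give
$\dim X\le2$. Then every mapping of $X$ to the $2$-connected complex $M$
would be null-homotopic, which $q_0$ is not. This proves (1). Since
$\dim_\Z X\le1$ would imply $\dim X\le1$, we also obtain (2).

By Lemma~\ref{lemproduct} we have $\dim_\pi X^m\le2m$, so $X^m$ is weakly
infinite-dimensional by Lemma~\ref{lemwid}. Finally, a compactum with
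property $C$ satisfies $\dim=\dim_\Z$ (Ancel~\cite{An}, combined with the
Edwards--Walsh theorem~\cite{Wa}). Hence $X$ is not a $C$-space.
\end{proof}

\section{Convex-valued selections}\label{S:convex}

Let $\mathcal W_1,\mathcal W_2,\dots$ be locally finite open coverings of
a non-empty space $X$. Put
$T_n=\mathcal W_1\times\dots\times\mathcal W_n$ and
$T=\bigcup_{n\ge1}T_n$. For $t=(W_1,\dots,W_n)\in T_n$ write $|t|=n$ and
$W_t=W_1\cap\dots\cap W_n$. We write $t\le s$ if $t$ is an initial segment
of $s$.

Let $E$ be the Banach space of functions $\mu\colon T\to\R$ with finite
norm $\|\mu\|=\sum_t2^{-|t|}|\mu(t)|$. Let $P\subset E$ be the closed
convex set of non-negative functions such that
$$\sum_{t\in T_1}\mu(t)=1,\qquad
\mu(t)=\sum\{\mu(s)\mid t\le s,\ |s|=|t|+1\}\quad\text{for all }t\in T.$$
One may think of $P$ as the set of probability measures on
$\prod_n\mathcal W_n$. For a finite set $S\subset T$ put
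$$w(S)=\sum_{t\in S}2^{-|t|},\qquad
\mu[S]=\sum\{\mu(s)\mid s\in T_N,\ t\le s\text{ for some }t\in S\},$$
where $N\ge|t|$ for all $t\in S$. For $\mu\in P$ the number $\mu[S]$ does
not depend on $N$. It is continuous and affine in $\mu$, monotone in $S$,
and at most $\sum_{t\in S}\mu(t)$.

Let $Y$ be the set of all $\mu\in P$ such that for every $\ep>0$ there is
a finite $S\subset T$ with $w(S)<\ep$ and $\mu[S]>1-\ep$. Define
$$F(x)=\{\mu\in Y\mid\mu(t)=0\text{ whenever }x\notin W_t\}.$$

\begin{lem}\label{lemmeasures}
The set $Y$ is a convex $G_\delta$-subset of $E$. The mapping
$F\colon X\to Y$ is lower semicontinuous, and its values are non-empty,
convex and closed in $Y$.
\end{lem}

\begin{proof}
For a fixed $\ep$ the condition defining $Y$ is open in $P$, and it is
enough to take $\ep=1/i$. So $Y$ is a $G_\delta$-set. If $S$ and $S'$
serve for $\mu$ and $\mu'$ with $\ep/2$, then $S\cup S'$ serves for every
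convex combination of $\mu$ and $\mu'$ with $\ep$. So $Y$ is convex.
Clearly $F(x)$ is convex and closed in $Y$.

For $z\in\prod_n\mathcal W_n$ let $\delta_z\in P$ be the characteristic
function of the set of initial segments of $z$. Taking for $S$ a single
long initial segment, we see that $\delta_z\in Y$. If all terms of $z$
contain $x$, then $\delta_z\in F(x)$. Thus $F(x)\ne\varnothing$.

Fix $\mu\in F(x)$ and $n$. The set $T_n(x)=\{t\in T_n\mid x\in W_t\}$ is
finite, so $O=\bigcap\{W_t\mid t\in T_n(x)\}$ is a neighbourhood of $x$.
Let $x'\in O$. Continue each $t\in T_n(x)$ to a sequence $z(t)$ all of
whose terms contain $x'$. Then
$\mu'=\sum_{t\in T_n(x)}\mu(t)\delta_{z(t)}$ lies in $F(x')$ and agrees
with $\mu$ on $T_1\cup\dots\cup T_n$. Hence $\|\mu-\mu'\|\le2^{1-n}$, and
$F$ is lower semicontinuous.
\end{proof}

\begin{thm}\label{thmGdelta}
For a paracompact space $X$ the following are equivalent:
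\begin{itemize}
\item[(1)] $X$ is a $C$-space;
\item[(2)] if $Y$ is a $G_\delta$-subset of a Banach space, then every
lower semicontinuous mapping $F\colon X\to Y$ whose values are convex and
closed in $Y$ has a continuous selection;
\item[(3)] the same holds for convex $G_\delta$-subsets $Y$.
\end{itemize}
\end{thm}

\begin{proof}
The implication (1)$\Rightarrow$(2) is the theorem of Gutev and
Valov~\cite{GV}, and (2)$\Rightarrow$(3) is trivial.

Assume (3) and let $\{\mathcal U_j\}$ be a sequence of open coverings of
$X$. For $n\ge1$ choose a locally finite open covering $\mathcal W_n$
which refines all $\mathcal U_j$ with $2^n\le j<2^{n+1}$. By
Lemma~\ref{lemmeasures} the corresponding mapping $F$ has a continuous
selection $x\mapsto\mu_x$.

For a set $\sigma\subset T_n$ with $1\le|\sigma|<2^n$ elements put
$$V_\sigma=\Bigl\{x\in X\Bigm|\min_{t\in\sigma}\mu_x(t)>2^{-n}
\text{ and }
\min_{t\in\sigma}\mu_x(t)>\sup_{t\in T_n\setminus\sigma}\mu_x(t)\Bigr\},$$
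where an empty supremum is $0$. This set is open, because the selection is
continuous in the norm of $E$. It lies in $W_t$ for each $t\in\sigma$. If
$\sigma\ne\sigma'$ have the same number of elements, choose
$t\in\sigma\setminus\sigma'$ and $t'\in\sigma'\setminus\sigma$. Then
$\mu_x(t)>\mu_x(t')$ on $V_\sigma$, and the opposite inequality holds on
$V_{\sigma'}$. So for $1\le k<2^n$ the family
$$\mathcal V_{2^n+k}=\{V_\sigma\mid\sigma\subset T_n,\ |\sigma|=k\}$$
is disjoint and refines $\mathcal U_{2^n+k}$. For the remaining indices
$j$ let $\mathcal V_j$ be empty.

We check that these families cover $X$. Let $x\in X$. Since $\mu_x\in Y$,
there is a finite set $S$ with
$$\sum_{t\in S}\mu_x(t)\ge\mu_x[S]>\tfrac12>w(S)=\sum_{t\in S}2^{-|t|}.$$
Hence for some $n$ the set $\sigma=\{t\in T_n\mid\mu_x(t)>2^{-n}\}$ is not
empty. It has fewer than $2^n$ elements, since $\sum_{t\in T_n}\mu_x(t)=1$.
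Then $x\in V_\sigma$.
\end{proof}

\section{Selections of mappings with uniformly retractable values}
\label{S:retracts}

For $m\ge2$ and a non-empty set $J\subset\{1,\dots,m\}$ put
$$C_J=\{y\in[0,1]^m\mid y_j=0\text{ for }j\notin J\},\qquad
S_J=\{y\in C_J\mid\max_jy_j=1\}.$$
Define a linear embedding $e_m\colon\R^m\to l_2$ by
$$e_m(y)=\frac1m\Bigl(\sum_jy_j,\ y_1,\dots,y_m,0,0,\dots\Bigr).$$
Note that $\|e_m(y)\|\le\frac2m\sum_j|y_j|$. Hence each set $e_m(S_J)$ has
a point of norm at most $2/m$. On the other hand,
$\|e_m(1,\dots,1)\|\ge1$.

The cube $e_m([0,1]^m)$ lies within $m^{-1/2}$ of the unit segment of the
first axis. Therefore the closed convex hull $D$ of the union of these
cubes is compact.

\begin{lem}\label{lemuniform}
The sets $\{0\}$, $D$ and all sets $e_m(S_J)$ form a uniform family of
retracts.
\end{lem}

\begin{proof}
For $\{0\}$ and $D$ take the nearest point retractions. Now fix $m$, $J$
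and $i\in J$, and put $d(y)=1-\max_jy_j$. For $y\in C_J$ let $y'$ be
obtained from $y$ by replacing $y_i$ with $\min\{1,y_i+m\,d(y)\}$. If
$d(y)\ge1/m$, then $d(y')=0$, so in all cases $d(y')\le1/m$. Let $\rho(y)$
be obtained from $y'$ by adding $d(y')$ to each coordinate with index in
$J$. Then $\rho$ is a retraction of $C_J$ onto $S_J$, and
$\sum_j|\rho(y)_j-y_j|\le2$.

Compose the nearest point retraction of $l_2$ onto the convex set
$e_m(C_J)$ with $e_m\circ\rho\circ e_m^{-1}$. We obtain a retraction $r_S$
onto $S=e_m(S_J)$ such that
$$\|r_S(y)-y\|\le\dist(y,S)+4/m.$$
Given $\ep>0$, the number $\delta=\ep/2$ serves for all $m>8/\ep$. Only
finitely many sets $S$ remain. Each of them is compact and $r_S$ is
continuous, so a smaller $\delta$ serves for them too.
\end{proof}

\begin{thm}\label{thmretracts}
For a metrizable space $X$ the following are equivalent:
\begin{itemize}
\item[(1)] $X$ is locally finite-dimensional;
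\item[(2)] every lower semicontinuous mapping $F\colon X\to l_2$ whose
values form a uniform family of retracts has a continuous selection.
\end{itemize}
\end{thm}

\begin{proof}
Assume (1). The members of a uniform family of retracts are contractible,
and the family is equi-$LC^n$ for every $n$. By Michael's
theorem~\cite{Mi56}, over a finite-dimensional closed subset of $X$ every
selection of $F$ given on a smaller closed set can be extended. Take a
locally finite covering of $X$ by finite-dimensional closed sets,
well-order it, and extend a selection over its members one at a time. This
proves (2).

Now suppose that a point $x_0$ has no finite-dimensional neighbourhood. By
the countable sum theorem, every neighbourhood of $x_0$ contains closed
sets $\{x\mid a\le\dist(x,x_0)\le b\}$, $a>0$, of arbitrarily large
dimension. So we can choose disjoint closed sets
$X_m\subset X\setminus\{x_0\}$, $m\ge2$, which converge to $x_0$ and
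satisfy $\dim X_m\ge m-1$. By Alexandroff's theorem there is an essential
mapping $g_m$ of $X_m$ onto the standard simplex $\Delta\subset\R^m$. For
$x\in X_m$ let $J(x)$ be the set of indices of non-zero coordinates of
$g_m(x)$. Define
$$F(x)=\begin{cases}
\{0\},&\text{if }x=x_0,\\
e_m(S_{J(x)}),&\text{if }x\in X_m,\\
D,&\text{otherwise.}
\end{cases}$$
The mapping $F$ is lower semicontinuous on $X_m$, because
$J(x')\supset J(x)$ for $x'\in X_m$ close to $x$. It is lower
semicontinuous on the closed set $\{x_0\}\cup\bigcup_mX_m$, because
$\dist(0,F(x))\le2/m$ for $x\in X_m$. Off this set its value $D$ contains
all other values. So $F$ is lower semicontinuous on $X$. By
Lemma~\ref{lemuniform} its values form a uniform family of retracts.

Suppose that $s$ is a continuous selection of $F$. For $x\in X_m$ let
$h_m(x)\in\Delta$ be the vector $e_m^{-1}(s(x))$ divided by the sum of its
coordinates. Then $h_m(x)$ lies in the smallest face of $\Delta$
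containing $g_m(x)$. Hence on $g_m^{-1}(\partial\Delta)$ the mappings
$g_m$ and $h_m$ are linearly homotopic in $\partial\Delta$. If $h_m$
missed the barycenter of $\Delta$, radial projection and the homotopy
extension theorem would show that $g_m$ is inessential.

So $h_m(x_m)$ is the barycenter for some $x_m\in X_m$. This means that
$s(x_m)=e_m(1,\dots,1)$, and so $\|s(x_m)\|\ge1$. But $x_m\to x_0$ and
$s(x_0)=0$, a contradiction.
\end{proof}

\section{Applications}\label{S:appl}

Until Corollary~\ref{cornecessary}, $X$ denotes the compactum of
Theorem~\ref{thmmain}. The Edwards--Walsh theorem~\cite{Wa} says that a
compactum with $\dim_\Z\le n$ is a cell-like image of a compactum of
dimension $\le n$. Fix a cell-like mapping $f\colon Y\to X$ with
$\dim Y\le2$.

\begin{thm}\label{thmcelllike}
There is a cell-like mapping $q\colon S^5\to W$ onto a weakly
infinite-dimensional compactum with $\dim W=\infty$ such that
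$$q^*\colon E^*(B,A)\to E^*(q^{-1}(B),q^{-1}(A))$$
is an isomorphism for every spectrum $E$ and all closed sets
$A\subset B\subset W$.
\end{thm}

\begin{proof}
Embed $Y$ in $S^5$, and let $q$ be the quotient mapping onto
$W=S^5\cup_fX$. It is cell-like, and $\dim W=\infty$ since $X\subset W$.
If $U\subset W$ is open, then $U\setminus X$ is homeomorphic to an open
subset of $S^5$. So $(\dag)$ gives $\pi_c^k(U)=0$ for $k>5$. Thus
$\dim_\pi W\le5$, and $W$ is weakly infinite-dimensional by
Lemma~\ref{lemwid}.

If $E$ has finitely many non-zero homotopy groups, then $q^*$ is an
isomorphism by the Vietoris--Begle theorem and the five lemma. Let $E$ be
bounded below and fix a degree $k$. Both $B$ and $q^{-1}(B)$ have
$\dim_\pi\le5$. By Lemma~\ref{lemspectra}, for large $N$ the $N$-connected
cover of $E$ has zero cohomology in degrees $k$ and $k+1$ on both pairs.
So in degree $k$ we may replace $E$ by its $N$-th Postnikov section, and
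the previous case applies. An arbitrary spectrum is the homotopy colimit
of its connective covers, which are bounded below.
\end{proof}

Upper semicontinuous mappings with cell-like compact values admit
approximations over spaces with $\ed\le[L]$, provided that $[L]\le[S^n]$
\cite[Theorem~2.6]{BCK}. The next corollary shows that $S^n$ cannot be
replaced here by $QS^n$.

\begin{cor}
Embed $Y$ in $l_2$. Then the upper semicontinuous mapping
$f^{-1}\colon X\to l_2$, whose values are cell-like compacta of dimension
$\le2$, does not admit approximations.
\end{cor}

\begin{proof}
Fix $\ep>0$. There is a mapping $r$ of $Y$ to a $2$-dimensional polyhedron
such that $f$ takes each fiber of $r$ to a set of diameter less than
$\ep$. Extend $r$ over a neighbourhood of $Y$ in $l_2$. By compactness,
the graph of $f^{-1}$ has a neighbourhood $\mathcal U$ such that
$\dist(x,x')<\ep$ whenever $(x,y),(x',y')\in\mathcal U$ and $r(y)=r(y')$.
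If the graph of $g\colon X\to l_2$ lies in $\mathcal U$, then $r\circ g$
is an $\ep$-mapping of $X$ to a $2$-dimensional polyhedron. If such $g$
existed for every $\ep$, we would have $\dim X\le2$.
\end{proof}

Theorems~\ref{thmmain} and~\ref{thmGdelta} together show that Karasev's
necessary condition~\cite{Ka} is not sufficient.

\begin{cor}
The weakly infinite-dimensional compactum $X$ admits a lower
semicontinuous mapping to a convex $G_\delta$-subset of a Banach space,
with convex and relatively closed values, which has no continuous
selection.
\end{cor}

Finally, a bound on dimension is necessary in the selection theorem
\cite[Theorem~6.4]{BCK}. Recall that a multivalued mapping $F$ is
{\it lower $[L]$-continuous} if for every point $(x,y)$ of its graph and
every neighbourhood $O$ of $y$ there is a neighbourhood $O'$ of $y$ with
the following property. For all $x'$ near $x$, any mapping to
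$F(x')\cap O'$ from a closed subset of a paracompact space with
$\ed\le[L]$ extends over that space as a mapping to $F(x')\cap O$.

\begin{cor}\label{cornecessary}
Let $L$ be a CW-complex. Suppose that over every compactum with
$\ed\le[L]$, each lower $[L]$-continuous mapping to $l_2$ whose values are
compact absolute retracts has a continuous selection. Then the dimensions
of all compacta with $\ed\le[L]$ are bounded by one integer.
\end{cor}

\begin{proof}
Otherwise there are compacta $Z_m$ with $\ed Z_m\le[L]$ and
$\dim Z_m\ge m$. Let $Z$ be the one-point compactification of their
disjoint union. Then $\ed Z\le[L]$ by the countable sum theorem, and $Z$
is not locally finite-dimensional. Theorem~\ref{thmretracts} gives a lower
semicontinuous mapping $F\colon Z\to l_2$ without selections whose values
form a uniform family of retracts.

This mapping is lower $[L]$-continuous. Indeed, for $z'$ near $z$ the set
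$F(z')$ meets a given small open ball about a point $y\in F(z)$. A mapping
to this intersection extends to a mapping to the closed ball, which is an
absolute extensor for paracompact spaces. The retraction $r_{F(z')}$ takes
this ball into a prescribed neighbourhood of $y$ if the radius is small
enough. This contradicts the assumption.
\end{proof}

\end{document}
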